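# Sharp Low-Degree Bounds and Precise Error Rates for Testing Against Random Regular Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of distinguishing a uniformly random $d$-regular graph from one with hidden structure, such as communities, a coloring, or a noisy covering map onto a fixed base graph. Detection is believed to be hard below the Kesten–Stigum threshold. The usual evidence for such a belief is a lower bound against low-degree polynomials, and this has been missing because the edges of a regular graph are dependent. We prove such a bound for a general class of planted regular graphs. It holds up to the exact threshold, for polynomials of degree up to a constant times the number of vertices, and it identifies the limiting value of the low-degree advantage. In particular, it establishes the low-degree version of the conjecture of Kunisky and Yu on noisy lifts of non-bipartite Ramanujan graphs.

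We follow the strategy of Moitra and Wein, which matches a sharp norm bound with a positive result. Here the match shows that the low-degree likelihood ratio is asymptotically a function of short cycle counts. This lets us carry the exact constant over to simple graphs, where we have no orthogonal basis. Conditional on the analogue of their conjecture, it also determines the best error rates achievable in subexponential time.

## 1 Introduction

Random regular graphs are a standard source of hard instances for cuts, colorings and independent sets. A common way to argue that they are hard is to hide a solution in the graph and show that efficient algorithms cannot notice the change. When the null model has independent edges, low-degree polynomials give a well-developed tool for this. We develop that tool for the case where the null model is regular.

### 1.1 Planted regular graphs

Fix $d\ge3$ and let $N=dn$ be even. Each of $n$ vertices has $d$ *half-edges*. A *pairing* $M$ is a perfect matching of the $N$ half-edges, and it defines a $d$-regular multigraph. Let $\mathcal Q$ be the uniform law on pairings, and let $S$ be the event that the multigraph is simple. The conditional law $\mathcal Q^S$ gives the uniformly random $d$-regular graph.

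Let $\Sigma$ be a finite set of colors with a fixed-point-free involution $a\mapsto\bar a$. A coloring $x$ of the half-edges is *balanced* if $N_a=N_{\bar a}$ for all $a$, where $N_a$ counts half-edges of color $a$. For balanced $x$, let $\mathcal P_x$ be uniform over the pairings that join each color $a$ to $\bar a$. The *pattern* of a vertex is the multiset of its $d$ colors, and $\pi_x$ is the empirical distribution of patterns.

**Definition 1.1 (Planted regular model).** Let $x=x_n$ be a random balanced coloring, and let $\pi$ be a distribution on patterns in which every color appears. Assume that:

- the law of $x$ is invariant under permuting the vertices, and under permuting the half-edges at any vertex;
- only patterns in the support of $\pi$ occur, and $\Pr(\|\pi_x-\pi\|>\eta)\le e^{-\Omega(n)}$ for every fixed $\eta>0$.

The planted model is $\mathcal P=\mathbb E_x\mathcal P_x$, and $\mathcal P^S$ is $\mathcal P$ conditioned on $S$. The task is to test $\mathcal Q^S$ against $\mathcal P^S$, given only the graph.

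Draw a pattern from $\pi$ and order it at random. Let $\nu(a)$ be the law of its first color and $\Lambda(a,b)$ the joint law of its first two colors. The stochastic matrix
$$T(a,b)=\Lambda(\bar a,b)/\nu(a)$$
describes the colors seen along a non-backtracking path, and $\nu$ is stationary for it. Define
$$T_0=T-\mathbf 1\nu^\top,\qquad \rho=\text{spectral radius of }T_0,\qquad \delta_k=\operatorname{tr}T_0^k=\operatorname{tr}T^k-1 .$$
The *Kesten–Stigum threshold* is $(d-1)\rho^2=1$.

The following examples are checked in Appendix A.2.

- **Regular block model.** There are $q$ equal communities, and a fraction $\Theta_{ij}$ of the half-edges of community $i$ lead to community $j$, where $\Theta$ is symmetric and stochastic. Then $\rho$ is the second largest absolute eigenvalue of $\Theta$. Planted colorings are the case of zero diagonal.
- **Random lifts.** The graph is a random covering of a fixed connected $d$-regular multigraph, the *base*. If the base is non-bipartite and Ramanujan, then $(d-1)\rho^2\le1$.
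- **Noise.** Given any model and $\epsilon\in(0,1)$, cut each edge independently with probability $\epsilon$ and re-pair the freed half-edges uniformly. This *$\epsilon$-noisy* model again satisfies Definition 1.1, and $\rho$ is multiplied by $1-\epsilon$.

Detection can be statistically possible below the threshold. Take lifts of $K_4$, which is Ramanujan. Under $\mathcal Q$, the expected number of colorings that exhibit the graph as such a lift is $(24/12^{3/2})^{n+o(n)}$. This is exponentially small, and remains so if a small fraction of the edges may be violated. So exhaustive search detects slightly noisy lifts of $K_4$. The question is whether any efficient test does.

### 1.2 Evidence for hardness

The low-degree framework [HS17, Hop18, KWB19] measures the power of degree-$D$ polynomials by their *advantage*
$$\mathrm{Adv}_D=\sup_{\deg f\le D}R(f),\qquad R(f)=\frac{\mathbb E_{\mathcal P^S}[f]}{\sqrt{\mathbb E_{\mathcal Q^S}[f^2]}} .$$
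Here $f$ ranges over polynomials in the entries of the adjacency matrix. A bounded advantage rules out strong separation of the two laws by such polynomials. When $D=\omega(\log n)$, it is the standard evidence against polynomial-time detection.

For the block model with independent edges, the advantage is bounded below the Kesten–Stigum threshold [HS17, BBKMW21]. Those proofs expand the likelihood ratio in the Fourier basis of the Erdős–Rényi measure, which has no direct counterpart for regular graphs.

Work on regular graphs has instead relied on the *local statistics* hierarchy of semidefinite programs. Banks, Mohanty and Raghavendra [BMR21] introduced it and analyzed it for the regular block model. Bandeira, Banks, Kunisky, Moore and Wein [BBKMW21] treated equitable block models. Kunisky and Yu [KY24] treated lifts. They conjectured that noisy lifts of a Ramanujan graph cannot be detected in polynomial time, and derived from this the hardness of several certification problems.

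These lower bounds concern constant levels of the hierarchy. A low-degree analysis for a regular null model was left open; see [KY24] and the survey [Wei25]. Other work on dependent null models, such as [CGGV25], uses edges that are independent given latent variables. To our knowledge, no bound on $\mathrm{Adv}_D$ with $D=\omega(\log n)$ was known for regular graphs in a regime where detection is statistically possible.

### 1.3 Our contributions

**Theorem 1.2 (Main result, informal).** *Consider any planted regular model. If $(d-1)\rho^2<1$, then polynomials of degree $cn$ have bounded advantage for some $c>0$, and the advantage converges to the value attained by short cycle counts. If $(d-1)\rho^2\ge1$, then cycle counts detect the planted structure in nearly linear time.*

The precise statement is Theorem 2.5, which is unconditional. It covers every noisy lift of a non-bipartite Ramanujan graph, at every noise level. The linear degree is optimal up to the constant, because every function of the graph has degree at most $dn/2$.

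**Theorem 1.3 (Error rates, informal).** *Assume the analogue of the strong low-degree conjecture of [MW23]. For a noisy model below the threshold, no test running in time $\exp(n^{1-\Omega(1)})$ has a better tradeoff between type I and type II errors than counting short cycles.*

The precise statement is Corollary 2.7.

The organizing idea comes from Moitra and Wein [MW23], who studied the spiked Wigner model. They observed that if an explicit test attains a sharp upper bound on the norm of the low-degree likelihood ratio, then no room is left for a better test. Without the degree restriction, this is closely related to small subgraph conditioning [RW94, Jan95]. We use the idea twice: to obtain the error rates, and to compute the exact advantage under $\mathcal Q^S$ without constructing orthogonal polynomials for that measure.

### Notation

Limits are taken as $n\to\infty$ with $d$, $\Sigma$ and $\pi$ fixed. Constants $C$ and $c$ may depend on the model and may change from line to line. Norms and inner products of functions of pairings are those of $L^2(\mathcal Q)$. We write $(m)_j=m(m-1)\cdots(m-j+1)$, and $[t^j]$ for the coefficient of $t^j$.

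## 2 Main Results

### 2.1 Background

A function of pairings has *degree at most $D$* if it is a polynomial of degree at most $D$ in the indicators $\mathbb 1\{e\in M\}$. This includes degree-$D$ polynomials in the adjacency matrix. Let $g^{\le D}$ be the orthogonal projection of $g$ onto these functions. Put $g^{=k}=g^{\le k}-g^{\le k-1}$ and $g^{>D}=g-g^{\le D}$. With $L=d\mathcal P/d\mathcal Q$, the advantage in the unconditioned pairing model is $\|L^{\le D}\|$.

Let $X_k$ count the cycles of length $k$, so that $S=\{X_1=X_2=0\}$. Let $\lambda_k=(d-1)^k/(2k)$, and let $Z_1,Z_2,\dots$ be independent with $Z_k\sim\mathrm{Poisson}(\lambda_k)$. Define
$$W_K(z)=\prod_{k=3}^K(1+\delta_k)^{z_k}e^{-\lambda_k\delta_k},$$
with $0^0=1$. Define $\widetilde W_K$ in the same way with the product starting at $k=1$.

The sequence $W_K=W_K(Z)$ is a mean-one martingale with $\mathbb EW_K^2=\exp(\sum_{k=3}^K\lambda_k\delta_k^2)$. If $(d-1)\rho^2<1$, then $W_K$ and $\widetilde W_K$ converge in $L^2$ to limits $W$ and $\widetilde W$, and
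$$\mathbb EW^2=\exp\Big(\sum_{k\ge3}\lambda_k\delta_k^2\Big),\qquad \mathbb E\widetilde W^2=\exp\Big(\sum_{k\ge1}\lambda_k\delta_k^2\Big).$$

A sequence of tests *achieves* $(\alpha,\beta)$ if it rejects the null with probability at most $\alpha+o(1)$ under $\mathcal Q^S$ and at least $\beta-o(1)$ under $\mathcal P^S$. By the Neyman–Pearson lemma in dual form, the best power at size $\alpha$ in an experiment with likelihood ratio $W$ is
$$\phi(\alpha)=\inf_{u>0}\{u\alpha+\mathbb E(W-u)_+\}.$$

### 2.2 Our Approach

#### Step 1: A positive result

**Proposition 2.1.** *For fixed $K$, the vector $(X_1,\dots,X_K)$ converges in distribution, with all joint moments, to a vector of independent Poisson variables. The means are $\lambda_k$ under $\mathcal Q$ and $\lambda_k(1+\delta_k)$ under $\mathcal P$.*

This is a standard computation [Bol80, Jan95, MNS15], which we give in Appendix A.1. It follows that $\mathcal Q(S)$ and $\mathcal P(S)$ have positive limits. It also follows that the same convergence holds for $(X_3,\dots,X_K)$ under $\mathcal Q^S$ and $\mathcal P^S$.

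#### Step 2: A matching bound in the pairing model

**Theorem 2.2.** *If $(d-1)\rho^2<1$, then there is $c>0$ such that*
$$\limsup_{n\to\infty}\|L^{\le cn}\|^2\le\mathbb E\widetilde W^2 .$$

#### Step 3: Saturation, and passing to simple graphs

Because Steps 1 and 2 match, they determine the low-degree likelihood ratio itself and not only its norm.

**Proposition 2.3.** *Suppose $(d-1)\rho^2<1$ and let $c$ be as in Theorem 2.2. For every fixed polynomial $p$ in finitely many variables,*
$$\limsup_{n\to\infty}\|L^{\le cn}-p(X)\|^2\le\mathbb E(\widetilde W-p(Z))^2 .$$

*Proof.* The function $p(X)$ has bounded degree, so $\langle L^{\le cn},p(X)\rangle=\mathbb E_{\mathcal P}\,p(X)$ for large $n$. By Proposition 2.1, this tends to $\mathbb E[\widetilde Wp(Z)]$, and $\|p(X)\|^2\to\mathbb E\,p(Z)^2$. Expand the square and apply Theorem 2.2. ∎

Conditioning on $S$ is not harmless for the advantage. A polynomial can be small on simple graphs and very large on other multigraphs. We therefore work with $f\mathbb 1_S$, and show that it is extremely close to having low degree.

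**Proposition 2.4.** *For every $c\in(0,1/2)$ there is $c'>0$ such that, for large $n$ and every $f$ of degree at most $c'n$,*
$$\|(f\mathbb 1_S)^{>cn}\|\le n^{-c'n}\|f\mathbb 1_S\| .$$

These ingredients give our main theorem.

**Theorem 2.5.** *Consider any planted regular model.*

*(a) If $(d-1)\rho^2<1$, then there is $c'>0$ such that for every $D=D_n$ with $D\to\infty$ and $D\le c'n$,*
$$\lim_{n\to\infty}\mathrm{Adv}_D^2=\exp\Big(\sum_{k\ge3}\frac{(d-1)^k\delta_k^2}{2k}\Big)<\infty .$$

*(b) If $(d-1)\rho^2\ge1$, then $\mathrm{Adv}_D\to\infty$ whenever $D\to\infty$. Moreover, a test running in time $n^{1+o(1)}$ achieves $(0,1)$.*

*Proof.* Polynomials are dense in $L^2$ of any finite product of Poisson laws. By Proposition 2.1, a polynomial $p$ in $X_3,\dots,X_K$ satisfies $R(p)\to\mathbb E[W_Kp(Z)]/\sqrt{\mathbb E\,p(Z)^2}$. Hence $\liminf\mathrm{Adv}_D^2\ge\mathbb EW_K^2$ for every $K$, whenever $D\to\infty$.

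(a) It remains to prove the upper bound. Take $c<1/2$ from Theorem 2.2 and $c'$ from Proposition 2.4. Let $\deg f\le c'n$ and $g=f\mathbb 1_S$.

We first note that $L\le|\Sigma|^N$. Indeed, by symmetry, the nonzero value of $d\mathcal P_x/d\mathcal Q$ is the number of colorings with the same color counts as $x$, divided by the number of those that are compatible with a given pairing. Therefore, uniformly in $f$,
$$\mathbb E_{\mathcal P}\,g=\langle g,\mathbb 1_SL^{\le cn}\rangle+\langle g^{>cn},L\rangle\le\|g\|\big(\|\mathbb 1_SL^{\le cn}\|+o(1)\big).$$

Let $s_Q$ and $s_P$ be the limits of $\mathcal Q(S)$ and $\mathcal P(S)$. On the event $Z_1=Z_2=0$ we have $\widetilde W=(s_P/s_Q)W$, and $W$ is independent of that event. Apply Proposition 2.3 with polynomials $p(Z)$ tending to $\widetilde W$ in $L^2$. This gives
$$\limsup\|\mathbb 1_SL^{\le cn}\|^2\le\mathbb E\big[\widetilde W^2\,\mathbb 1\{Z_1=Z_2=0\}\big]=\frac{s_P^2}{s_Q}\,\mathbb EW^2 .$$
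Since $R(f)=\sqrt{\mathcal Q(S)}\,\mathbb E_{\mathcal P}g/(\mathcal P(S)\|g\|)$, we conclude that $\limsup\mathrm{Adv}_D^2\le\mathbb EW^2$.

(b) Up to $o(1)$, the number $\delta_k/\rho^k$ is a nonempty sum of $k$th powers of complex numbers of modulus one. So the Cesàro means of its square have a limit that is at least $1$. Hence $\sum_k\lambda_k\delta_k^2=\infty$, which gives $\mathrm{Adv}_D\to\infty$.

The $\delta_k$ are bounded, so also $\sum_k\lambda_k(\sqrt{1+\delta_k}-1)^2=\infty$. Thus the Hellinger affinity between the two limit laws of $(X_3,\dots,X_K)$ tends to $0$ as $K\to\infty$. Threshold $W_K(X)$ at $1$, with $K=K_n\le\log\log n$ growing slowly enough. The cycle counts can be computed in time $n^{1+o(1)}$. ∎

#### Consequence for error rates

To pass from polynomials to general algorithms we need a conjecture. The following is the conjecture of [MW23], in its corrected form with bounded outputs, transferred to our setting.

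**Conjecture 2.6.** *Fix an $\epsilon$-noisy planted regular model and $0<\gamma_1<\gamma_2$. Suppose $f=f_n$ is computable, possibly with randomness, in time $\exp(O(n^{\gamma_1}))$, and takes values in $[1/B,B]$ for a constant $B$. Then $\limsup R(f)\le\limsup\mathrm{Adv}_{n^{\gamma_2}}$.*

**Corollary 2.7.** *Consider an $\epsilon$-noisy model with $(d-1)\rho^2<1$. Every $(\alpha,\beta)$ with $\beta<\phi(\alpha)$ is achieved in polynomial time. Assuming Conjecture 2.6, no $(\alpha,\beta)$ with $\beta>\phi(\alpha)$ is achieved in time $\exp(O(n^\gamma))$, for any $\gamma<1$.*

We have $\phi(0)=0$, so this rules out strong detection in particular.

### 2.3 Discussion

Theorem 2.5 concerns polynomials. The hardness statement in Corollary 2.7, and hence the conjecture of [KY24] for general algorithms, remains conditional. Low-degree conjectures fail for some other distributions [HW21, BHJK25], and we state ours only for noisy models. We apply the noise in the pairing model and condition on simplicity afterwards. Kunisky and Yu also consider a bipartite null model, which we do not treat.

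It would be interesting to allow infinitely many colors. Harangi and Márton [HM26] recently distinguished the random $d$-process from the uniform model for $d\ge31$, using an excess of cycles caused by the hidden arrival times of the edges. That is the mechanism of Theorem 2.5(b), but the $d$-process does not satisfy Definition 1.1.

### 2.4 Proof Overview

For Theorem 2.2 we use *harmonic* polynomials on pairings, a notion studied by Filmus and Lindzey [FL22]. These do not provide an orthogonal basis, but a sum-of-squares identity bounds their norm from below by the norm of their coefficients. That is the only direction we need.

This reduces $\|L^{=k}\|$ to a sum over partial pairings, averaged over two independent colorings. Wick's formula turns the sum into a Taylor coefficient of a generating function in boundedly many variables, which we bound by Cauchy's estimate. The matrix $T_0$ is not normal for lifts. We make a complex orthogonal change of variables so that its spectral radius, and not its norm, controls the bound.

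For Proposition 2.4 we take many discrete derivatives along random transpositions of half-edges. These derivatives detect every high-degree component. On the other hand, they annihilate $f\mathbb 1_S$ unless a constant fraction of the transpositions close short cycles.

## 3 Proofs

### 3.1 Harmonic polynomials

Let $k\le N/4$, and let $\mathcal H_k$ be the set of partial pairings with $k$ pairs. For $w:\mathcal H_k\to\mathbb R$, put $f_w(M)=\sum_{H\subseteq M}w(H)$ and $|w|^2=\sum_Hw(H)^2$.

We also view $w$ as a function of $2k$-tuples of half-edges. Its value is $w(\{h_1h_2,\dots,h_{2k-1}h_{2k}\})$ if the entries are distinct, and $0$ otherwise. Call $w$ *harmonic* if its sum over any one coordinate vanishes.

**Lemma 3.1.** *The functions $f_w$ with $w$ harmonic are exactly the functions of degree at most $k$ that are orthogonal to all functions of lower degree. They satisfy $\|f_w\|^2\ge N^{-k}|w|^2$.*

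*Proof.* Let $p_j=\prod_{i=1}^j(N-2i+1)^{-1}$, the probability that $M$ contains $j$ given disjoint pairs. Let $w$ be harmonic. Fix $H\in\mathcal H_j$ with $j\le k$, and let $V(H)$ be its set of half-edges.

If $H'\in\mathcal H_k$ is compatible with $H$, then it consists of some $A\subseteq H$ together with $k-|A|$ pairs that avoid $V(H)$. Hence
$$\mathbb E_{\mathcal Q}[f_w\mathbb 1\{H\subseteq M\}]=\sum_{A\subseteq H}p_{j+k-|A|}\sum_{\substack{H''\in\mathcal H_{k-|A|}\\ V(H'')\cap V(H)=\emptyset}}w(A\cup H'').$$

Write the inner sum as a sum over tuples. By harmonicity, the range of each coordinate can be changed from the complement of $V(H)$ to $V(H)$, at the cost of a sign. There is an even number of such coordinates, so the signs cancel. The nonzero terms now have $2(k-|A|)$ distinct entries in $V(H)\setminus V(A)$.

If $j<k$, there are no such terms, which proves orthogonality. If $j=k$, the inner sum equals the sum of $w(H')$ over all $H'\supseteq A$ with $V(H')=V(H)$. Multiplying by $w(H)$ and summing over $H$ gives
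$$\|f_w\|^2=\sum_{|V|=2k}\ \sum_{A}p_{2k-|A|}\Big(\sum_{H\supseteq A,\ V(H)=V}w(H)\Big)^2 ,$$
where $A$ ranges over the partial pairings inside $V$. Keeping only $|A|=k$ gives $\|f_w\|^2\ge p_k|w|^2\ge N^{-k}|w|^2$.

Finally, consider the orthogonal complement of the harmonic vectors in $\mathbb R^{\mathcal H_k}$. It is spanned by the indicators of the sets $\{H_0\cup\{hh'\}\}_{h'}$, for $H_0\in\mathcal H_{k-1}$ and $h\notin V(H_0)$. For such a vector $w$ we have $f_w=\mathbb 1\{H_0\subseteq M\}$, which has degree at most $k-1$. So every function of degree at most $k$ is a harmonic $f_w$ plus a function of lower degree. ∎

Consequently, any law $\mathcal P'$ with density $L'$ satisfies
$$\|L'^{\,=k}\|\le N^{k/2}\sup_{w\text{ harmonic},\,|w|=1}\ \sum_{H\in\mathcal H_k}w(H)\,\mathcal P'(H\subseteq M).\tag{1}$$

We record a crude bound for $L_x=d\mathcal P_x/d\mathcal Q$. The partial pairings with $j$ pairs between the colors $a$ and $\bar a$ number $\binom{N_a}{j}^2j!$, and each has probability $1/(N_a)_j$. The sum of their squared probabilities is therefore at most $1/j!$. By (1), Cauchy–Schwarz and the multinomial theorem, every balanced $x$ satisfies
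$$\|L_x^{=k}\|^2\le(|\Sigma|N)^k/k! .\tag{2}$$

### 3.2 A generating function

For a vector of pattern frequencies $\varpi$, define $\nu_\varpi$ and $\Lambda_\varpi$ from $\varpi$ as $\nu$ and $\Lambda$ were defined from $\pi$. Let $x,x'$ be independent and uniform among the colorings with frequencies $\varpi$. For $\zeta:\Sigma^2\to\mathbb C$, set
$$\Psi(\zeta)=\mathbb E\prod_h\big(1+\zeta(x_h,x'_h)\big),\qquad q(\zeta)=\binom d2\,\zeta^\top(\Lambda_\varpi\otimes\Lambda_\varpi)\zeta .$$
The product runs over all half-edges, and $\top$ denotes transposition without conjugation.

**Lemma 3.2.** *There are $\eta_0,\sigma_0,C>0$ with the following property. Suppose that $\|\varpi-\pi\|\le\eta_0$, that $\sigma:=\|\zeta\|_\infty\le\sigma_0$, and that $\zeta$ has $\nu_\varpi$-mean zero in each argument. Then*
$$|\Psi(\zeta)|\le C\exp\big(n|q(\zeta)|+Cn\sigma^3\big).$$
*If also $\sigma=O(n^{-1/2})$, then $\Psi(\zeta)=e^{nq(\zeta)}+O(n^{-1/2})$.*

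*Proof.* For patterns $p,p'$, let $F(p,p')=\mathbb E\prod_{i=1}^d(1+\zeta(a_i,a_i'))$, where $(a_i)$ and $(a'_i)$ are independent random orderings of $p$ and $p'$. Now let $p,p'$ be independent with law $\varpi$. The centering of $\zeta$ gives
$$F=1+O(\sigma),\qquad \mathbb E[F\mid p],\ \mathbb E[F\mid p']=1+O(\sigma^2),\qquad \bar F:=\mathbb EF=1+q(\zeta)+O(\sigma^3).$$

The quantity $\Psi$ is the expectation of $\prod_vF(p_v,p'_v)$ for i.i.d. patterns, conditioned on both sequences having frequencies $\varpi$. Let $m+1$ be the size of the support of $\pi$. For $\eta_0$ small, Stirling's formula shows that each of the two conditioning events has probability $\omega\asymp n^{-m/2}$.

We use Fourier inversion, with angles $\theta$ indexed by patterns and one angle fixed to $0$. With normalized Haar measure on $[-\pi,\pi]^m$,
$$\Psi=\omega^{-2}\iint\Phi(\theta,\theta')^n\,e^{-in\langle\theta+\theta',\varpi\rangle}\,d\theta\,d\theta',\qquad \Phi=\mathbb E\big[F\,e^{i\theta_p}e^{i\theta'_{p'}}\big].$$

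Let $\varphi=\mathbb Ee^{i\theta_p}$ and $s^2=1-|\varphi|^2$, so that $s\asymp|\theta|$. Define $\varphi'$ and $s'$ likewise. The variable $e^{i\theta_p}-\varphi$ has mean zero and mean square $s^2$. Expanding both exponentials around their means,
$$\Phi=\bar F\varphi\varphi'+O\big(\sigma^2(s+s')+\sigma ss'\big).\tag{3}$$

Since $|\varphi\varphi'|\le1-(s^2+s'^2)/2$, for $\sigma_0$ small we obtain
$$|\Phi|\le|\bar F|\exp\big(-(s^2+s'^2)/4+C\sigma^4\big).$$
The integral of $e^{-n(s^2+s'^2)/4}$ is $O(n^{-m})=O(\omega^2)$. This proves the first claim.

Replacing $\Phi$ by $\bar F\varphi\varphi'$ in the integral gives exactly $\bar F^n$. Suppose $\sigma=O(n^{-1/2})$. By (3), the replacement changes the integrand by at most
$$Cn\big(\sigma^2(s+s')+\sigma ss'\big)e^{-(n-1)(s^2+s'^2)/4}.$$
This integrates to $O(n^{-1/2}\omega^2)$. Finally, $\bar F^n=e^{nq(\zeta)}+O(n^{-1/2})$. ∎

### 3.3 Proof of Theorem 2.2

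By the invariance in Definition 1.1, conditionally on $\pi_x=\varpi$ the coloring $x$ is uniform among those with frequencies $\varpi$. Let $L_\varpi$ be the corresponding density, so that $\|L^{=k}\|\le\mathbb E_\varpi\|L_\varpi^{=k}\|$. Throughout, $1\le k\le cn$, where $c$ will be chosen last. Until the final paragraphs we assume that $\varpi$ is close to $\pi$, so that every $N_a$ is of order $n$.

**Product form.** For each pair of colors $\{a,\bar a\}$, let $\Gamma_a=\Gamma_{\bar a}$ be an independent Gamma variable with shape $N_a+1$. Then $\mathbb E\Gamma_a^{-j}=1/(N_a)_j$ for $j\le N_a$.

Let $J$ be the permutation matrix of the involution. Put $G=\operatorname{diag}(N/\Gamma_a)$ and $\mathsf K=G^{1/2}JG^{1/2}$. For $H\in\mathcal H_k$, we have exactly
$$\mathcal P_x(H\subseteq M)=N^{-k}\,\mathbb E_\Gamma\prod_{hh'\in H}\mathsf K(x_h,x_{h'}).$$

Let $\Pi=I-\mathbf 1\nu_\varpi^\top$ and $\kappa=\Pi\mathsf K\Pi^\top$. The difference $\mathsf K-\kappa$ is a sum of functions of a single argument. A harmonic $w$ annihilates every product that contains such a factor. So we may replace $\mathsf K$ by $\kappa$ in (1), and Cauchy–Schwarz gives
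$$\|L_\varpi^{=k}\|\le\mathbb E_\Gamma\sqrt{B_k},\qquad B_k:=N^{-k}\sum_{H\in\mathcal H_k}\Big(\mathbb E_x\prod_{hh'\in H}\kappa(x_h,x_{h'})\Big)^2 .\tag{4}$$

**Wick's formula.** Write $J=UU^\top$ with $U$ a complex square matrix, and put $Y=\Pi G^{1/2}U$. Then $\kappa=YY^\top$ and $\nu_\varpi^\top Y=0$.

Let $g$ be a standard real Gaussian vector indexed by $\Sigma^2$, and let $\xi=(Y\otimes Y)g$. Then $\xi$ has $\nu_\varpi$-mean zero in each argument, and $\mathbb E\xi\xi^\top=\kappa\otimes\kappa$. Write the square in (4) using two independent colorings. Wick's formula then gives
$$B_k=N^{-k}\,\mathbb E_g\,[t^{2k}]\,\Psi(t\xi).\tag{5}$$
Moreover,
$$q(t\xi)=\binom d2t^2\,g^\top(E\otimes E)g,\qquad E:=Y^\top\Lambda_\varpi Y .$$

**Choice of $U$.** Consider the limiting parameters $\varpi=\pi$ and $G=\operatorname{diag}(1/\nu(a))$. There $\kappa=\mathsf K-\mathbf 1\mathbf 1^\top$ and $\kappa\Lambda=T_0$. So the limiting matrix $E_0$ is complex symmetric and has the same characteristic polynomial as $T_0$.

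Fix $r>\rho$ with $(d-1)r^2<1$. We may replace $U$ by $UO$ for any complex matrix $O$ with $OO^\top=I$, and this replaces $E_0$ by $O^\top E_0O$. By Lemma B.1, we can therefore assume that $\|E_0\|_{\rm op}<r$.

Call $(\varpi,\Gamma)$ *good* if $\|\varpi-\pi\|\le\eta$ and $|\Gamma_a/N_a-1|\le\eta$ for all $a$. By continuity, we can fix $\eta\le\eta_0$ so that $\|E\|_{\rm op}\le r$ and $Y$ is bounded for all good parameters.

**Geometric decay.** Let the parameters be good. For $g\ne0$, apply Cauchy's estimate on the circle
$$|t|^2=\frac{k}{n\binom d2r^2|g|^2}.$$
On this circle, $n|q(t\xi)|\le k$ and $\|t\xi\|_\infty\le C\sqrt{k/n}$. So Lemma 3.2 applies when $c$ is small, and it gives
$$N^{-k}\big|[t^{2k}]\Psi(t\xi)\big|\le C\Big(\frac{e(d-1)r^2|g|^2}{2k}\Big)^ke^{Ck\sqrt c}.$$
We have $\mathbb E|g|^{2k}\le Ck^C2^kk!$ and $k!\le C\sqrt k\,(k/e)^k$. Hence, for $c$ small enough, there is $\vartheta<1$ such that
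$$B_k\le Ck^C\big((d-1)r^2e^{C\sqrt c}\big)^k\le C\vartheta^{2k}.\tag{6}$$

**Fixed levels.** Fix $k$, and suppose that $\varpi\to\pi$ and $\Gamma_a/N_a\to1$. By the second part of Lemma 3.2, for each $g$,
$$\Psi(zN^{-1/2}\xi)\to\exp\Big(\tfrac{d-1}2\,z^2\,g^\top(E_0\otimes E_0)g\Big)$$
locally uniformly in $z\in\mathbb C$. So the coefficients of $z^{2k}$ converge.

These coefficients are polynomials of degree $2k$ in $g$, so their Gaussian expectations converge too. By (5), $B_k\to b_k$, where the $b_k$ are defined by the power series identity
$$\sum_{k\ge0}b_ky^k=\det\big(I-y(d-1)E_0\otimes E_0\big)^{-1/2}=\exp\Big(\sum_{j\ge1}\lambda_j\delta_j^2y^j\Big).$$
In particular, $b_k\ge0$ and $\sum_kb_k=\mathbb E\widetilde W^2$.

**Bad parameters.** The parameters fail to be good with probability $e^{-\Omega(n)}$. When $\|\varpi-\pi\|>\eta$, we use (2). When only $\Gamma$ is at fault, we use
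$$B_k\le\frac{N^k\|\kappa\|_\infty^{2k}}{k!},\qquad \|\kappa\|_\infty\le4\max_a\frac N{\Gamma_a},\qquad \mathbb E\Big(\frac N{\Gamma_a}\Big)^{2k}=\frac{N^{2k}}{(N_a)_{2k}}\le C^k,$$
together with Cauchy–Schwarz. In both cases the contribution to $\|L^{=k}\|$ is at most
$$e^{-c_0n}\sqrt{(CN)^k/k!},$$
where $c_0>0$ does not depend on $c$. For $c$ small, this is at most $e^{-c_0n/2}$.

**Conclusion.** By (4) and (6), $\|L^{=k}\|\le C\vartheta^k+2e^{-c_0n/2}$ for all $1\le k\le cn$. For fixed $k$, the parameters converge in probability, so bounded convergence gives $\limsup\|L^{=k}\|^2\le b_k$. Also $L^{=0}=1$ and $b_0=1$. Summing over $k$ proves the theorem. ∎

### 3.4 Proof of Proposition 2.4

Let $D'=\lfloor cn\rfloor$, $k=\lfloor D'/2\rfloor$ and $g=f\mathbb 1_S$. We take $c'$ small enough that $\deg f\le k/4$. The symmetric group $\mathfrak S_N$ on half-edges acts on pairings. Let $s_1,\dots,s_k$ be uniformly random disjoint transpositions, and define the orthogonal projection
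$$\Delta=\prod_{i=1}^k\frac{1-s_i}2 .$$
We bound $\mathbb E\|\Delta g\|^2$ from below and from above.

**Lemma 3.3.** *We have $\mathbb E\|\Delta g\|^2\ge(D'/2N)^k\,\|g^{>D'}\|^2$.*

*Proof.* For a partition $\mu$ of $N$, put $j(\mu)=N-\mu_1$. Suppose $j(\mu)\le2D'$. By the branching rule, an irreducible representation of type $\mu$ is spanned by vectors that are each fixed by the pointwise stabilizer of some set of $2D'$ half-edges.

A function with this invariance depends only on the pairs inside that set, so it has degree at most $D'$. Hence $g^{>D'}$ lies in the isotypic components with $j(\mu)>2D'$.

The operator $\mathbb E\Delta$ is central. It acts on type $\mu$ by the normalized trace of $\Delta$, which is nonnegative. It suffices to show that this trace is at least $(j/4N)^k$ when $j=j(\mu)\ge4k$.

By Frobenius's formula (see [DS81]), the normalized character of a transposition is the sum of the contents of $\mu$ divided by $\binom N2$. This is at most $(\mu_1-1)/(N-1)$. So the $(-1)$-eigenspace of $s_1$ makes up a fraction at least $j/2N$ of the dimension.

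This eigenspace is a representation of $\mathfrak S_{N-2}$. Its constituents $\mu'$ are contained in $\mu$, so they have $j(\mu')\ge j-2$. By induction, the normalized trace of $\Delta$ is at least
$$\prod_{i=0}^{k-1}\frac{j-2i}{2N}\ge\Big(\frac j{4N}\Big)^k.\qquad∎$$

**Lemma 3.4.** *For some constant $C$, we have $\mathbb E\|\Delta g\|^2\le2^k(C/n)^{k/C}\|g\|^2$.*

*Proof.* For $A\subseteq[k]$, put $s_A=\prod_{i\in A}s_i$, so that $\Delta g(M)=2^{-k}\sum_A(-1)^{|A|}g(s_AM)$. Call $(M,s)$ *active* if this is nonzero. Being active is unchanged when $M$ is replaced by $s_AM$. By Jensen's inequality and the invariance of $\mathcal Q$,
$$\mathbb E\|\Delta g\|^2\le\mathbb E\big[g(M)^2\,\mathbb 1\{\text{active}\}\big]\le\|g\|^2\max_{M\in S}\Pr_s(\text{active}).$$

Fix a simple $M$. Each indicator $\mathbb 1\{e\in s_AM\}$ depends on at most two coordinates of $A$. So $f(s_AM)$ is a polynomial of degree at most $k/2$ in the indicator vector of $A$.

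Call $i$ *relevant* if $\mathbb 1_S(s_AM)$ depends on the $i$th coordinate of $A$. If more than $k/2$ indices are irrelevant, then the differences in those coordinates annihilate $g$. So activity requires at least $k/2$ relevant indices.

Add to the graph of $M$ one *link* for each $s_i$, joining the vertices of its two half-edges. The resulting multigraph has maximum degree at most $2d$. Add the links in order, and call a link *closing* if its endpoints are at distance at most $5$ just before it is added.

Suppose $i$ is relevant. Then some $s_AM$ has a loop $s_Ae$ or a double edge $s_Ae,s_Ae'$, where $e,e'\in M$, and $s_i$ moves a half-edge of $e$ or $e'$. The endpoints of $s_Ae$ are joined by a walk consisting of $e$ and at most two links, and likewise for $e'$. We obtain a closed walk of length at most $6$ that uses $e$ exactly once.

This walk contains a cycle through $e$. Since $M$ is simple, the cycle contains a link, and its last-added link is closing. So every relevant link lies within bounded distance of a closing link. As degrees are bounded, activity requires at least $k/C$ closing links.

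Given the earlier links and its first half-edge, each link has at least $N/2$ equally likely choices for its second half-edge. Only $O(1)$ of these make it closing. A union bound over the set of closing links finishes the proof. ∎

Together, the two lemmas give $\|g^{>D'}\|^2\le e^{O(n)}n^{-\Omega(n)}\|g\|^2$. This proves Proposition 2.4 after decreasing $c'$. ∎

### 3.5 Proof of Corollary 2.7

We have $\mathbb E|W-W_K|\to0$. So any $(\alpha,\beta)$ with $\beta<\phi(\alpha)$ is achieved by a randomized threshold test on $W_K(X)$, for a large constant $K$. This takes polynomial time.

For hardness we use a continuous version of the construction in [MW23]. Suppose a test running in time $\exp(O(n^\gamma))$ achieves $(\alpha,\beta)$ with $\beta>\phi(\alpha)$. Then there are a compact interval $I\subset(0,\infty)$ of positive length and a number $\tau>0$ such that
$$\beta-u\alpha\ge\mathbb E(W-u)_++\tau\qquad\text{for all }u\in I.$$

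Choose $B$ with $I\subset[1/B,B]$. For $u\in[0,B]$, define an event $A_u$ as follows.

- For $u<1/B$, it is the whole space.
- For $u\in I$, it is the event that the test rejects the null.
- Otherwise, it is $\{W_K(X)>u\}$.

Put $f=\int_0^B\mathbb 1_{A_u}\,du$. This function takes values in $[1/B,B]$ and is computable in time $\exp(O(n^\gamma))$.

Among subsets of $[0,\infty)$ of a given measure, an initial interval minimizes $\int2u\,du$. Hence $f^2\le\int_0^B2u\,\mathbb 1_{A_u}\,du$, and so
$$R(f)^2\ge2\,\mathbb E_{\mathcal P^S}f-\mathbb E_{\mathcal Q^S}f^2\ge2\int_0^B\big(\mathcal P^S(A_u)-u\,\mathcal Q^S(A_u)\big)\,du .$$

In the third case above, the integrand tends to $\mathbb E(W_K-u)_+$ by Proposition 2.1. In the first case, it equals $1-u\ge\mathbb E(W-u)_+-u$. Therefore
$$\liminf R(f)^2\ge2\int_0^B\mathbb E(W-u)_+\,du-B^{-2}-2B\,\mathbb E|W-W_K|+2\tau|I| .$$

As $B\to\infty$, the first term tends to $\mathbb EW^2$. Taking $B$ large and then $K$ large gives $\liminf R(f)^2>\mathbb EW^2$. But Conjecture 2.6 with $\gamma<\gamma_2<1$ and Theorem 2.5(a) give $\limsup R(f)^2\le\mathbb EW^2$, a contradiction. ∎

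## A Cycle Counts and Examples

### A.1 Proof of Proposition 2.1

The statement for $\mathcal Q$ is due to Bollobás [Bol80], and it also follows from the computation below with all edge weights equal to $1$.

Under $\mathcal P$, every moment we consider is at most a power of $n$. So we may discard the exponentially unlikely colorings and assume that $\|\pi_x-\pi\|\le\eta_n$, with $\eta_n\to0$ slowly. For a partial pairing $H$ of bounded size,
$$\mathcal P_x(H\subseteq M)=(1+o(1))\,N^{-|H|}\prod_{hh'\in H}\frac{\mathbb 1\{x_{h'}=\bar x_h\}}{\nu(x_h)} .$$
The patterns at boundedly many vertices are asymptotically independent with law $\pi$.

There are $(1+o(1))(nd(d-1))^k/(2k)$ possible $k$-cycles. Averaging the display over the colors, each is present with probability $N^{-k}(\operatorname{tr}T^k+o(1))$. This gives the mean $\lambda_k(1+\delta_k)$. For tuples of vertex-disjoint cycles, the computation factorizes.

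If distinct cycles share a vertex, then their union has more edges than vertices, so such tuples contribute $O(1/n)$. Thus all joint factorial moments converge to those of independent Poisson variables. ∎

### A.2 The examples

If a color should be paired with itself, we split it into two conjugate colors and give each to a uniformly random half of its half-edges. This does not change the law of the pairing, and it adds only zero eigenvalues to $T$. In each example, the required concentration of $\pi_x$ follows from bounded-difference inequalities for independent variables and for random permutations.

**Block model.** Choose the communities at random. Color the half-edges of community $i$ uniformly at random, subject to $N\Theta_{ij}/q+O(1)$ of them receiving the color $(i,j)$. The counts are chosen symmetric in $i,j$, even when $i=j$, and zero when $\Theta_{ij}=0$. The conjugate of $(i,j)$ is $(j,i)$. Then $T((i,j),(j,l))=\Theta_{jl}$, so the nonzero eigenvalues of $T$ are those of $\Theta$.

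**Lifts.** The colors are the directed edges of the base, and conjugation is reversal. A vertex above $v$ has one half-edge for each directed edge leaving $v$. Then $(d-1)T$ is the non-backtracking matrix of the base.

By the Ihara–Bass formula [Bas92], its eigenvalues are $\pm1$ and the roots of $\mu^2-\theta\mu+d-1$, where $\theta$ ranges over the adjacency eigenvalues of the base. The eigenvalue $\theta=d$ gives the roots $d-1$ and $1$. When $|\theta|\le2\sqrt{d-1}$, both roots have modulus $\sqrt{d-1}$. So a non-bipartite Ramanujan base has $(d-1)\rho^2\le1$.

**Noise.** Recolor the freed half-edges with a new self-paired color $\star$. Given the new coloring, the new pairing is uniform among the compatible ones. Except with probability $e^{-\Omega(n)}$, there are at most $\eta n$ loops before the noise. So the new limiting pattern law replaces each color by $\star$ independently with probability $\epsilon$.

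Consider the functions that vanish at $\star$ and have $\nu$-mean zero. On this subspace, the new transition matrix acts as $(1-\epsilon)T$. On the quotient by this subspace, it has rank one. Hence the nonzero eigenvalues of $T_0$ are multiplied by $1-\epsilon$.

## B A Lemma on Complex Symmetric Matrices

**Lemma B.1.** *Let $E$ be a complex symmetric matrix with spectral radius less than $r$. Then there is a complex matrix $O$ with $OO^\top=I$ and $\|O^\top EO\|_{\rm op}<r$.*

*Proof.* Let $A$ be a nilpotent Jordan block, and let $P$ be the permutation matrix that reverses the coordinates. The matrix $V=(I+iP)/\sqrt2$ is unitary, and
$$VAV^{-1}=\tfrac12(A+A^\top)+\tfrac i2(PA-AP)$$
is symmetric. So for every $\eta>0$, the Jordan block $\mu I+A$ is similar to the symmetric matrix $\mu I+\eta VAV^{-1}$, which has norm at most $|\mu|+\eta$.

It follows that $E$ is similar to a complex symmetric matrix of norm less than $r$. Two complex symmetric matrices that are similar are similar through a complex orthogonal matrix [Gan59, Chapter XI]. ∎

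## References

[Bas92] H. Bass. The Ihara–Selberg zeta function of a tree lattice. *International Journal of Mathematics*, 1992.

[BBKMW21] A. S. Bandeira, J. Banks, D. Kunisky, C. Moore, and A. S. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. *COLT*, 2021.

[BHJK25] R.-D. Buhai, J.-T. Hsieh, A. Jain, and P. K. Kothari. The quasi-polynomial low-degree conjecture is false. *FOCS*, 2025.

[BMR21] J. Banks, S. Mohanty, and P. Raghavendra. Local statistics, semidefinite programming, and community detection. *SODA*, 2021.

[Bol80] B. Bollobás. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. *European Journal of Combinatorics*, 1980.

[CGGV25] A. Carpentier, S. M. Giancola, C. Giraud, and N. Verzelen. Low-degree lower bounds via almost orthonormal bases. Preprint, 2025.

[DS81] P. Diaconis and M. Shahshahani. Generating a random permutation with random transpositions. *Zeitschrift für Wahrscheinlichkeitstheorie und Verwandte Gebiete*, 1981.

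[FL22] Y. Filmus and N. Lindzey. Harmonic polynomials on perfect matchings. *FPSAC*, 2022.

[Gan59] F. R. Gantmacher. *The Theory of Matrices*, Volume 2. Chelsea, 1959.

[HM26] V. Harangi and K. Márton. An excess of cycles in the random $d$-process. arXiv:2612.10804, 2026.

[Hop18] S. Hopkins. *Statistical Inference and the Sum of Squares Method*. PhD thesis, Cornell University, 2018.

[HS17] S. B. Hopkins and D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. *FOCS*, 2017.

[HW21] J. Holmgren and A. S. Wein. Counterexamples to the low-degree conjecture. *ITCS*, 2021.

[Jan95] S. Janson. Random regular graphs: asymptotic distributions and contiguity. *Combinatorics, Probability and Computing*, 1995.

[KWB19] D. Kunisky, A. S. Wein, and A. S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. *ISAAC Congress*, 2019.

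[KY24] D. Kunisky and X. Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. *FOCS*, 2024.

[MNS15] E. Mossel, J. Neeman, and A. Sly. Reconstruction and estimation in the planted partition model. *Probability Theory and Related Fields*, 2015.

[MW23] A. Moitra and A. S. Wein. Precise error rates for computationally efficient testing. arXiv preprint, 2023; revised 2025.

[RW94] R. W. Robinson and N. C. Wormald. Almost all regular graphs are Hamiltonian. *Random Structures & Algorithms*, 1994.

[Wei25] A. S. Wein. Computational complexity of statistics: new insights from low-degree polynomials. Preprint, 2025.
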